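\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb}
\usepackage{hyperref}

\def\C{{\mathbb C}}
\def\R{{\mathbb R}}
\def\Q{{\mathbb Q}}
\def\Z{{\mathbb Z}}
\def\PP{{\mathbb P}}
\def\PS{{\mathbb P}_{\mathbf\Sigma}}
\def\Gm{{\mathbb G}_{\mathrm m}}
\def\cL{{\mathcal L}}
\def\cG{{\mathcal G}}
\def\oo{{\mathfrak o}}
\def\ii{{\rm i}}
\def\Vol{\operatorname{Vol}}
\def\Gal{\operatorname{Gal}}
\def\Spec{\operatorname{Spec}}
\def\mir{\operatorname{mir}}
\def\res{\operatorname{res}}
\def\Re{\operatorname{Re}}
\def\Im{\operatorname{Im}}
\def\BM{{\mathrm{BM}}}

\theoremstyle{definition}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\begin{document}
\title[Integral structures as Galois modules]{Integral structures in local mirror symmetry as Galois modules}
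\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We strengthen the coincidence of the A-brane and B-brane integral structures of a toric Calabi-Yau Deligne-Mumford stack to an isomorphism of Galois modules. Near the large radius limit, the K-group of the stack is identified with the relative \'etale cohomology of its Hori-Vafa mirror. The Galois group acts by an Adams operation, a Kummer twist and an adelic Gamma class. The result is integral and torus-equivariant, and it holds in every dimension. It applies over real and $p$-adic fields, and in positive characteristics prime to the orders of the stabilizers.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Toric Calabi-Yau stacks and their mirrors over a valued field}

Let $d\geq1$ and $r=d+1$, and let $\deg$ be the last coordinate on $N=\Z^r$. Fix vectors $v_i=(\bar v_i,1)\in N$, $1\le i\le n$, which span $N_\R$. Let $\Delta$ be their convex hull and $C$ the cone over it. A regular triangulation $\Sigma$ of $\Delta$ with vertices among the $v_i$ determines a toric Calabi-Yau stack $\PS$, see \cite{BCS}. We view simplices as subsets of $\{1,\dots,n\}$ and also as cones. The letter $\sigma$ always denotes a maximal simplex. Its normalized volume is $\Vol\sigma$, and we put $\nu=\prod_\sigma\Vol\sigma$.

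The Hori-Vafa mirror of $\PS$ is the hypersurface
\[
Z_f=\{f=0\}\subset T=\Gm^d,\qquad f=\sum_{i=1}^n x_iz^{\bar v_i}.
\]
It makes sense for nonzero coefficients $x_i$ in any field $F$. Suppose that $F$ has an absolute value. For $j\notin\sigma$ write $v_j=\sum_{i\in\sigma}c_{ji}v_i$, and put
\[
q_{\sigma j}=x_j\prod_{i\in\sigma}x_i^{-c_{ji}},\qquad \|x\|=\max_{\sigma,\ j\notin\sigma}|q_{\sigma j}|,
\]
where an empty maximum is $0$. Then $\|x\|<1$ exactly when the heights $-\log|x_i|$ induce $\Sigma$. The large radius limit is $\|x\|\to0$.

For $F=\C$, Han \cite[Theorem 1.5, Corollary 5.5]{Han} proved that the A-brane and B-brane integral structures coincide, a local version of a conjecture of Hosono \cite{Hosono}. His precise statement is that the periods of $\R_{>0}^d$ and of its transports around the large radius limit are the Gamma series central charges of the line bundles on $\PS$. The lattice spanned by these cycles is thereby matched with $K_0(\PS)$. He leaves open which homology group this lattice is \cite[\S3.3]{Han}.

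The cohomology of the mirror carries more than periods. With finite coefficients it has an action of $\Gal(\bar F/F)$, where $\bar F$ is a separable closure. We show that this action can also be read off from $\PS$.

\subsection{The main results}

We first need the full lattice over $\C$, in equivariant form. Let $Y=\Gm^r$ and $W=z_rf=\sum x_iz^{v_i}$. The projection $Y\to T$ identifies $V=\{W=1\}$ with $T\setminus Z_f$, and we write $\iota:V\to T$ for the resulting open immersion. Put $M=N^\vee$. Let $\cL$ be the local system on $Y(\C)$ whose stalks are the free abelian groups on the fibers of $\exp:M_\C\to Y(\C)$. Our group of A-branes is the $\Z[M]$-module
\[
H(f)=H^d(T(\C),\iota_!\cL).
\]
By Poincar\'e duality, its classes are represented by locally finite $d$-cycles with coefficients in $\cL$ whose supports are closed in $T(\C)$ and avoid $Z_f$. On the other side, let $K$ be the K-group of $\PS$ equivariant for the dense torus, and let $R_i\in K$ be the class of $\mathcal O(D_i)$.

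\begin{theorem}\label{complex}
Let $F=\C$, let $\|x\|$ be sufficiently small, and fix logarithms of the $x_i$. There is an isomorphism of $\Z[M]$-modules $\mir:K\to H(f)$ which matches the A-brane and B-brane central charges as functions of the equivariant parameters. It induces an isomorphism $K_0(\PS)\cong H^d(T(\C),Z_f;\Z)$ that sends line bundles to Han's mirror cycles.
\end{theorem}

For a general field $F$, fix compatible roots of unity $\zeta_m$ and compatible roots $x_i^{1/m}$. The cyclotomic character $\chi$ and the Kummer cocycles $\kappa_i$ are defined by
\[
g(\zeta_m)=\zeta_m^{\chi(g)},\qquad g(x_i^{1/m})=\zeta_m^{\kappa_i(g)}x_i^{1/m}.
\]
We denote by $\psi^a$ the Adams operation $R_i\mapsto R_i^a$. Let $B_g(X_1,X_2)$ be the adelic Beta function of Ihara and Anderson, which records the action of $g$ on the homology of Fermat curves. It is recalled in \S\ref{beta}.

\begin{definition}\label{gammaclass}
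The \emph{adelic Gamma class} of $\PS$ is
\[
\widehat\Gamma_g=\prod_{k=2}^nB_g(R_1\cdots R_{k-1},R_k).
\]
\end{definition}

\begin{theorem}[Main theorem]\label{main}
Let $F$ be complete for an absolute value, let $x\in(F^*)^n$ and let $m\geq 1$. Assume one of the following.
\begin{itemize}
\item[(a)] $F$ is non-archimedean, $m\nu$ is invertible in the residue field, and $\|x\|<1$.
\item[(b)] $F$ has characteristic zero, and $\|x\|$ is less than a positive constant depending on $\Sigma$, $F$ and $m$.
\end{itemize}
Then $\mir$ specializes to an isomorphism
\[
K_0(\PS)\otimes\Z/m\ \xrightarrow{\ \sim\ }\ H^d_{\text{\'et}}\big(T_{\bar F},Z_{f,\bar F};\Z/m(d)\big),
\]
under which $g\in\Gal(\bar F/F)$ acts by
\begin{equation}\label{formula}
E\ \longmapsto\ \widehat\Gamma_g\cdot\prod_{i=1}^nR_i^{-\kappa_i(g)}\cdot\psi^{\chi(g)}(E).
\end{equation}
The same holds equivariantly, for the groups $K_m$ and $H_m(f)$ of \S\ref{completion} and \S\ref{sheaves}. In case (a) the isomorphisms are compatible as $m$ varies.
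\end{theorem}

The word ``specializes'' has a precise meaning. Theorem \ref{sheafthm} gives a single isomorphism of \'etale sheaves on a henselian neighborhood of the large radius limit. Its complex fiber is $\mir$, and its fiber at $x$ is the map above.

Case (a) covers the whole region $\|x\|<1$. It determines the $\ell$-adic Galois lattice, including all extension classes. Examples \ref{sharp1} and \ref{sharp2} show that neither $m$ nor $\nu$ can be dropped from its invertibility hypothesis. Case (b) removes that hypothesis in characteristic zero, on a smaller region.

\subsection{Relation to the Gamma conjecture and idea of the proof}

Anderson \cite{And89} showed that $B_g(X_1,X_2)=\Gamma_g(X_1)\Gamma_g(X_2)/\Gamma_g(X_1X_2)$ after an extension of scalars, where $\Gamma_g$ is his hyperadelic Gamma function. Hence $\widehat\Gamma_g=\prod_i\Gamma_g(R_i)/\Gamma_g(\prod_iR_i)$, which explains the name. Formula \eqref{formula} is thus an \'etale counterpart of the leading term $t^\omega\widehat\Gamma$ of the periods in \cite{Han}. Logarithms become Kummer cocycles, powers of $2\pi\ii$ become the Adams operation, and odd zeta values become Soul\'e characters (Corollary \ref{soule}).

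The proof is a mirror version of localization at the torus fixed points. The equivariant K-group embeds into a product of Laurent polynomial rings, one for each $\sigma$. On the mirror, restriction to the fixed point $\sigma$ corresponds to degenerating $f$ to $f_\sigma=\sum_{i\in\sigma}z^{\bar v_i}$. This operation is algebraic, so it respects the Galois action, and for $f_\sigma$ the action is computed on Fermat varieties. Without equivariance these restrictions are in general not jointly injective. So the equivariant theory is needed even for the statement about $K_0(\PS)$.

\subsection{Comparison with related results}

Over $\C$, Iritani \cite{Iritani} matched the two lattices for compact weak Fano toric orbifolds. Fang, Liu, Yu and Zong \cite{FLYZ} proved Hosono's conjecture for toric Calabi-Yau 3-orbifolds, together with an equivariant version on the mirror curve. Theorem \ref{complex} is an extension of these results and of \cite{Han}, and here it serves mainly as the input to Theorem \ref{main}. Its proof uses tropical localization in the spirit of Abouzaid \cite{Abouzaid}, and a chart by chart description in the spirit of the coherent-constructible correspondence \cite{FLTZ}. The idea of obtaining Gamma series from Hankel and Pochhammer cycles attached to simplices is taken from Matsubara-Heo \cite{MH}.

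On the arithmetic side, the case where $\Delta$ is a unit segment is the definition of $B_g$ \cite{Ihara,And87}. Furusho \cite{Furusho} found the hyperadelic Gamma function in an $\ell$-adic analogue of Gauss's hypergeometric theorem. Dokchitser \cite{Dok} described the tame part of the $\ell$-adic cohomology of curves over discretely valued fields through subdivided Newton polygons. A link between the motivic Galois group, odd Chern characters and the Gamma function was pointed out by Kontsevich \cite{Kon}. Bai, Pomerleano and Seidel \cite{BPS} study a crystalline counterpart of the Gamma class. We are not aware of an earlier K-theoretic description of the \'etale Galois action in local mirror symmetry.

\subsection{Future directions}

We do not determine the Galois action with $\Z_p$-coefficients over a $p$-adic field. By Example \ref{sharp1}, formula \eqref{formula} needs a correction there, presumably by a $p$-adic Gamma series. Fields whose characteristic divides $\nu$ are not covered either. We also expect, but do not prove, that \eqref{formula} lifts to the motivic Galois group.

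\subsection{Organization of the paper}

Section \ref{secK} concerns K-groups and the adelic Gamma class. Theorem \ref{complex} is proved in Sections \ref{secA} and \ref{secZ}, and Theorem \ref{main} in Section \ref{secG}. Section \ref{secC} gives consequences and examples. Appendix \ref{app} treats a single simplex.

\section{K-groups and the adelic Gamma class}\label{secK}

\subsection{The equivariant K-group}

Embed $M$ into $\Z^n$ by $\mu\mapsto(\mu(v_i))_i$, and write $R^a=\prod R_i^{a_i}$. The quotient construction of $\PS$ gives the standard presentations (see \cite{BH})
\[
K=\Z[R_1^{\pm1},\dots,R_n^{\pm1}]\Big/\Big(\prod_{i\in I}(1-R_i):I\notin\Sigma\Big),\qquad K_0(\PS)=K\otimes_{\Z[M]}\Z.
\]
For $I\in\Sigma$ put $K_I=\Z[\Z^I]$. The restriction $K\to K_I$, $E\mapsto E_I$, sets $R_j=1$ for $j\notin I$. Let $J_I\subset K_I$ be the ideal generated by $\prod_{i\in I}(1-R_i)$. For $i\in\sigma$, let $\mu_{\sigma i}\in M$ take the value $\Vol\sigma$ on $v_i$ and vanish on the other vertices of $\sigma$. Put
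\[
\varpi=\prod_\sigma\prod_{i\in\sigma}(1-R^{\mu_{\sigma i}})\in\Z[M].
\]

\begin{lemma}\label{Klemma}
(i) The \v Cech complex $0\to K\to\prod_\sigma K_\sigma\to\prod_{\sigma<\sigma'}K_{\sigma\cap\sigma'}\to\cdots$ is exact.

(ii) $K$ is a free $\Z[M]$-module of rank $\Vol\Delta$.

(iii) $\varpi\cdot\prod_\sigma K_\sigma\subset\prod_\sigma J_\sigma\subset K$.
\end{lemma}

\begin{proof}
The splitting $\Z[R^{\pm1}]=\Z\oplus(1-R)\Z[R^{\pm1}]$ gives $K=\bigoplus_{I\in\Sigma}J_I$ and $K_{I'}=\bigoplus_{I\subset I'}J_I$. All restriction maps are projections. The $J_I$-part of the complex is the augmented cochain complex of the full simplex on the set $\{\sigma:\sigma\supset I\}$. This proves (i). Part (iii) follows because $\varpi_\sigma\in J_\sigma$.

Regular triangulations are shellable \cite[\S9.5]{DRS}. Choose a shelling, and let $\sigma^-$ be the smallest face of $\sigma$ that lies in no earlier simplex. The class $\prod_{i\in\sigma^-}(1-R_i)$ restricts to zero on all earlier simplices. Conversely, if $E$ restricts to zero on them, then $E_{\sigma\setminus i}=0$ for $i\in\sigma^-$, so this product divides $E_\sigma$. Hence $K$ has a filtration with quotients isomorphic to the $K_\sigma$. Each of these is free of rank $[\Z^\sigma:M]=\Vol\sigma$.
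\end{proof}

\subsection{Completion}\label{completion}

Let $p$ be zero or a prime not dividing $\nu$. From now on $m$ runs over the positive integers invertible in $\Z_{(p)}$, where $\Z_{(0)}=\Q$. Put $\widehat\Z'=\varprojlim\Z/m$ and
\[
K_m=K\otimes_{\Z[M]}(\Z/m)[M/mM],\qquad \widehat K=\varprojlim K_m .
\]
Define $K_{\sigma,m}$ and $\widehat K_\sigma$ in the same way. Since $\nu\Z^\sigma\subset M\subset\Z^\sigma$, we have $\widehat K_\sigma=\varprojlim(\Z/m)[\Z^\sigma/m\Z^\sigma]$.

\begin{lemma}\label{nzd}
(i) If $\mu$ is a nonzero element of a lattice $M'$, then $1-R^\mu$ is not a zero divisor in $\varprojlim(\Z/m)[M'/mM']$.

(ii) The map $\widehat K\to\prod_\sigma\widehat K_\sigma$ is injective.
\end{lemma}

\begin{proof}
(i) An element killed by $1-R^\mu$ is a $\mu$-invariant $\widehat\Z'$-valued measure on $M'\otimes\widehat\Z'$. Split a coset of $mM'$ into cosets of $mm'M'$. Translation by $m\mu$ permutes these, and the length of each orbit is the order of $\mu$ in $M'/m'M'$. The mass of the coset is divisible by this order for every $m'$, so it is zero.

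(ii) By Lemma \ref{Klemma}(iii), multiplication by $\varpi$ on $\widehat K$ factors through the given map. This multiplication is injective by (i) and Lemma \ref{Klemma}(ii).
\end{proof}

Thus $\widehat K$ is the image of $\varprojlim(\Z/m)[\Z^n/m\Z^n]$ in $\prod\widehat K_\sigma$. This defines $R^\kappa\in\widehat K$ for $\kappa\in(\widehat\Z')^n$, and the Adams operation $\psi^a$ for $a\in(\widehat\Z')^*$. Both descend to the quotients $K_m$ and $K_0(\PS)\otimes\Z/m$.

\subsection{The adelic Beta function}\label{beta}

Let $\Phi_m$ be the affine curve $s_1^m+s_2^m=1$, and let $\partial\Phi_m$ be its subset $s_1s_2=0$. Over $\C$, the curve retracts onto the preimage of $[0,1]$ under $s_1^m$. So $H_1(\Phi_m,\partial\Phi_m;\Z/m)$ is free of rank one over $(\Z/m)[X_1,X_2]/(X_1^m-1,X_2^m-1)$, where $X_k$ multiplies $s_k$ by $\zeta_m=e^{2\pi\ii/m}$. A generator is the positive real arc $e$. Being dual to \'etale cohomology, this group has an action of $\Gal(\bar\Q/\Q)$. Following \cite{And87}, define
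\[
B_g\in\varprojlim(\Z/m)[\Z^2/m\Z^2]\qquad\text{by}\qquad g(e)=B_g(X_1,X_2)\,e .
\]
Definition \ref{gammaclass} now gives an element $\widehat\Gamma_g\in\widehat K$. Projecting to either coordinate axis and taking the boundary of $e$, which consists of rational points, we find
\begin{equation}\label{normal}
B_g(X,1)=B_g(1,X)=1 .
\end{equation}

Let $\oo\subset\oo'\subset\bar\Q\subset\C$ be the henselization and a strict henselization of $\Z_{(p)}$, and put $G=\operatorname{Aut}(\oo'/\oo)$. For $p=0$ these are $\Q$, $\bar\Q$ and $\Gal(\bar\Q/\Q)$. The curves $\Phi_m$ and their cusps have good reduction at $p$, so $B_g$ is defined for $g\in G$.

In case (a) of Theorem \ref{main} we take $p$ to be the residue characteristic, and in case (b) we take $p=0$. In both cases $F$ is an $\oo$-algebra. We fix an extension $\oo'\to\bar F$. It provides the elements $\zeta_m\in\bar F$ and a homomorphism $\Gal(\bar F/F)\to G$, through which $\widehat\Gamma_g$ in \eqref{formula} is understood.

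\section{The lattice of A-branes via tropical geometry}\label{secA}

The following lemma holds for an absolute value, and with $\eta=1$ for a valuation of any rank.

\begin{lemma}\label{dominant}
Let $0<\eta\le1$ and $\|x\|<\eta^n$. Let $\Delta'$ be a face of $\Delta$, possibly $\Delta$ itself, and let $z\in Y(F)$. Put $h=\max_{v_i\in\Delta'}|x_iz^{v_i}|$. Then
\[
I=\{i: v_i\in\Delta',\ |x_iz^{v_i}|\ge\eta h\}\in\Sigma .
\]
\end{lemma}

\begin{proof}
Write $\sum_{i\in I}v_i=\sum_{i\in\sigma}c_iv_i$ for some $\sigma$, with $c_i\ge0$. Only vectors of $\Delta'$ occur, and $\sum c_i=|I|$. Therefore
\[
\prod_{j\in I\setminus\sigma}|q_{\sigma j}|=\prod_{i\in I}|x_iz^{v_i}|\prod_{i\in\sigma}|x_iz^{v_i}|^{-c_i}\ge\eta^{n}.
\]
This forces $I\subset\sigma$.
\end{proof}

In the rest of this section and in the next, $F=\C$, $x_i=e^{t_i}$, and $\|x\|$ is sufficiently small. For $u\in M_\C$ put
\[
u_i=t_i+\langle v_i,u\rangle,\qquad \rho_i=|e^{u_i}|,\qquad \vartheta_i=\Im u_i,\qquad\rho=\sum\rho_i .
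\]
Thus $W=\sum e^{u_i}$. Define $S_\delta=\{\Re W\ge\delta\rho\}\subset Y$.

\begin{theorem}\label{lattice}
There are isomorphisms of $\Z[M]$-modules $\mir_t:K\to H(f)$ with the following properties.
\begin{itemize}
\item[(i)] They are locally constant in $t$.
\item[(ii)] For real $t$, the class $\mir_t(1)$ is that of the positive real locus.
\item[(iii)] $\mir_t(R^aE)=\mir_{t-2\pi\ii a}(E)$ for $a\in\Z^n$.
\end{itemize}
For any $\Z[M]$-module $P$, the group $H^k(T,\iota_!(\cL\otimes P))$ is $K\otimes P$ if $k=d$, and is zero otherwise.
\end{theorem}

\begin{proof}
\textbf{Step 1.} We claim that
\begin{equation}\label{leray}
H^k(T,\iota_!\cL)\cong H^{k+1}(Y,Y\setminus S_0;\cL)\cong H^{\BM}_{2r-k-1}(S_0;\cL).
\end{equation}
The second isomorphism is Poincar\'e duality. For the first we use the Leray spectral sequence of $Y\to T$. Over a small ball that misses $Z_f$, the pair $(Y,Y\setminus S_0)$ is the product of the ball with $(\C^*,\{\Re W<0\})$. Its cohomology is the stalk of $\cL$ at $W=1$, placed in degree one and dual to the ray $W>0$.

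The hypersurface $Z_f$ is smooth by the estimate in Step 2. Take a small ball centered on $Z_f$, with $f$ as one of the coordinates. Over it, the projection $z_r:\{\Re W<0\}\to\C^*$ has half-balls as fibers, so the relative cohomology vanishes. This proves \eqref{leray}, and the same argument applies to $\cL\otimes P$. A cycle $L\subset V$ corresponds to the cone $\R_{>0}\cdot L$ obtained by scaling $z_r$.

\smallskip
\textbf{Step 2.} We show that the inclusions among the $S_\delta$, $|\delta|\le\frac12$, induce isomorphisms on $H^\BM_*(-;\cL)$. Give $Y$ a flat invariant metric. The function $\phi=\Re W/\rho$ satisfies
\[
|\nabla\phi|=\rho^{-1}\Big|\sum_i(e^{u_i}-\phi\rho_i)v_i\Big|.
\]
Where $|\phi|\le\frac23$, the $i$-th coefficient has modulus between $\rho_i/3$ and $2\rho_i$. By Lemma \ref{dominant}, the $v_i$ with $\rho_i\ge\eta\max_j\rho_j$ are linearly independent. Hence $|\nabla\phi|\ge c_1-c_2\eta$, with positive constants depending only on the $v_i$. Fix $\eta$ so small that this bound is positive. The metric is complete, so the gradient flow shows that the inclusions among the sets $Y\setminus S_\delta=\{\phi<\delta\}$ are homotopy equivalences.

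\smallskip
\textbf{Step 3.} The map $\Re u\mapsto\sum\rho_iv_i$ is a diffeomorphism from $M_\R$ to the interior $C^\circ$ of $C$ \cite[\S4.2]{Fulton}. It identifies $Y$ with $C^\circ\times\Theta$, where $\Theta=M_\R/2\pi M$.

Every point of $C$ is uniquely $\sum\xi_iv_i$, with $\xi_i\ge0$ supported on a simplex of $\Sigma$. The functions $\xi_i$ are Lipschitz on $C$. Replacing by zero all $\rho_i<\eta\max_j\rho_j$ gives a vector supported on a simplex. Hence $\sum|\xi_i-\rho_i|\le\varepsilon\rho$, where $\varepsilon\to0$ as $\|x\|\to0$. Put
\[
S'_\delta=\Big\{\sum\xi_i(\cos\vartheta_i-\delta)\ge0\Big\}\subset C^\circ\times\Theta .
\]
Then
\begin{equation}\label{sandwich}
S_{\delta+2\varepsilon}\subset S'_\delta\subset S_{\delta-2\varepsilon}.
\end{equation}

\smallskip
\textbf{Step 4.} We compute the homology of $S'_\delta$ for $|\delta|<1$. Let $O\subset C\times\Theta$ be the open set $\sum\xi_i(\cos\vartheta_i-\delta)<0$. Both $O$ and $C\times\Theta$ are manifolds with boundary, so they are homotopy equivalent to their interiors. Therefore
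\[
H^\BM_{2r-k}(S'_\delta;\cL)=H^k(C\times\Theta,O;\cL).
\]
For a cone $I\in\Sigma$, the set $O_I=O\cap(I\times\Theta)$ is open in $I\times\Theta$. It has nonempty convex fibers over
\[
\Theta_I=\{\cos\vartheta_i<\delta\text{ for some }i\in I\},
\]
and empty fibers elsewhere. So $O_I\to\Theta_I$ is a homotopy equivalence, and duality on $\Theta$ gives
\[
H^k(I\times\Theta,O_I;\cL)=H^k(\Theta,\Theta_I;\cL)=H_{r-k}(\Theta\setminus\Theta_I;\cL).
\]
The last group is the homology of the preimage of $\Theta\setminus\Theta_I$ in $M_\R$. This preimage is the disjoint union of the nonempty convex sets
\[
\{|\vartheta_i-2\pi a_i|\le\arccos\delta\ \text{ for } i\in I\},\qquad a\in\Z^I .
\]
So the group is $K_I$ for $k=r$ and zero otherwise. Restriction to a face of $I$ is the restriction map of Section \ref{secK}.

Now apply the Mayer-Vietoris spectral sequence to the closed cover of $C\times\Theta$ by the sets $\sigma\times\Theta$. By Lemma \ref{Klemma}(i), $H_*^\BM(S'_\delta;\cL)$ is $K$, placed in degree $r$. This identification is compatible with changes of $\delta$. The component $E_\sigma$ of a cycle depends only on its part over $\sigma^\circ$, and the cycle $\sigma^\circ\times\{\vartheta_i=2\pi a_i,\ i\in\sigma\}$ has component $R^a$.

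\smallskip
\textbf{Step 5.} By \eqref{sandwich} the families $S_\delta$ and $S'_\delta$ interlace. Within each family the inclusions induce isomorphisms, so the inclusions \eqref{sandwich} do as well. Together with \eqref{leray}, this defines $\mir_t$.

Properties (ii) and (iii) follow from the description of $E_\sigma$. Under a small change of $t$, a cycle in $S_{1/2}$ stays in $S_{1/4}$, its image in $C^\circ\times\Theta$ moves by a proper isotopy inside $S'_{1/8}$, and the convex sets of Step 4 keep their labels. This proves (i).

Finally, the pair $(Y,Y\setminus S_0)$ has the homotopy type of a finite CW pair. Its cochain complex with coefficients in $\cL$ is therefore a finite complex of free $\Z[M]$-modules. Its cohomology is free by Lemma \ref{Klemma}(ii), so it commutes with $\otimes P$.
\end{proof}

Taking $P=\Z$ gives $K_0(\PS)\cong H^d(T,Z_f;\Z)$. By (i)--(iii), $\mir(R^a)$ is the transport of $\R^d_{>0}$ along the loop $x_ie^{-2\pi\ii a_i\theta}$, $0\le\theta\le1$. This is the mirror cycle used in \cite{Han}.

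\section{Equivariant central charges}\label{secZ}

Let $\beta\in N_\C$ with $\Re\beta\in C^\circ$. For $0<\delta\le\frac12$, rotation of $z_r$ retracts $S_\delta$ properly onto its subset $W>0$. So every class in $H(f)$ is represented by a semialgebraic cycle $L\subset V\cap S_\delta$. Write $\beta=(\bar\beta,\deg\beta)$ and $du=\bigwedge_{k=1}^r dz_k/z_k$. The \emph{A-brane central charge} is
\begin{align*}
Z^{A,L}_\beta&=\frac{e^{-\pi\ii\deg\beta}}{(-2\pi\ii)^r}\int_{\R_{>0}\cdot L}e^{-W+\langle\beta,u\rangle}du\\
&=\frac{e^{-\pi\ii\deg\beta}\,\Gamma(\deg\beta)}{(-2\pi\ii)^r}\int_L\frac{z^{\bar\beta}}{f^{\deg\beta}}\frac{dz_1}{z_1}\wedge\cdots\wedge\frac{dz_d}{z_d}.
\end{align*}

The first integral is well defined on $H_r^\BM(S_\delta^+;\cL)$, where $S_\delta^+=\{\Re W\ge\delta\rho-2r\}$. To see this, write $\Re\beta=\sum b_iv_i$ with all $b_i>0$. On a lifted semialgebraic simplex in $S^+_\delta$ the function $\Im u$ is bounded. So the integrand is $O(\prod\rho_i^{b_i}e^{-\delta\rho_i})$, which decays exponentially in $|\Re u|$. The parts of the simplex over unit cubes in $\Re u$ have uniformly bounded volume, because their translates form a bounded semialgebraic family \cite[Chapter 5]{YC}. Thus the integral converges and Stokes' theorem \cite{OS} applies.

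The difference $S_\delta^+\setminus S_\delta$ is a product with a half-open interval, by homogeneity. So $S_\delta$ and $S^+_\delta$ have the same Borel-Moore homology. The same holds for $S'_\delta$ and its analogous enlargement $S_\delta'^+$.

Call $\beta$ \emph{generic} if no $\mu_{\sigma i}(\beta)$ is an integer. For such $\beta$, the \emph{B-brane central charge} of $E\in K$ is the Euler pairing of $E$ with the Gamma series, written as a sum over the fixed points:
\begin{equation}\label{ZB}
Z_\beta^{B,E}=\sum_\sigma\frac1{\Vol\sigma}\sum_l\frac{E_\sigma(e^{-2\pi\ii l})}{\prod_{i\in\sigma}(1-e^{-2\pi\ii l_i})}\prod_{i=1}^n\frac{x_i^{l_i}}{\Gamma(1+l_i)}.
\end{equation}
Here $l\in\C^n$ runs over the solutions of $\sum l_iv_i=-\beta$ with $l_j\in\Z_{\ge0}$ for $j\notin\sigma$.

\begin{proposition}\label{periods}
For generic $\beta$ the series \eqref{ZB} converges, and $Z_\beta^{A,\mir(E)}=Z_\beta^{B,E}$.
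\end{proposition}

\begin{proof}
For $\mu\in M$, multiplying $E$ by $R^\mu$ multiplies the integral and each term of the series by $e^{2\pi\ii\mu(\beta)}$. So $\varpi$ acts by a nonzero scalar. By Lemma \ref{Klemma}(iii) and Theorem \ref{lattice}(iii), we may assume that $E=\prod_{i\in\sigma}(1-R_i)$.

Use the $u_i$, $i\in\sigma$, as coordinates. Let $\mathsf H$ be the boundary of the half strip $\{\Re w\ge0,\ 0\le\Im w\le2\pi\}$, oriented outwards along the real axis. Hankel's formula reads
\[
\int_{\mathsf H}\exp(-e^w-lw)\,dw=\frac{-2\pi\ii\,e^{-\pi\ii l}}{\Gamma(1+l)}.
\]
Put $h=\max_{i\in\sigma}\rho_i$. Deform the product $\mathsf H^\sigma$ by replacing $\rho_i$ with $\max(\rho_i,\lambda h/(6r))$ for $0\le\lambda\le1$, and call the final cycle $\mathsf P$. Throughout the deformation, a coordinate with $\cos\vartheta_i\ne1$ has $\rho_i\le\max(1,h/(6r))$. Hence
\begin{equation}\label{decay}
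\sum_{i\in\sigma}\rho_i\big(\cos\vartheta_i-\tfrac12\big)\ge \frac h4-2r .
\end{equation}

On $\mathsf P$ all $\rho_i$ with $i\in\sigma$ are comparable to $h$. Since $\sum_ic_{ji}=1$, we get $\rho_j=O(\|x\|h)$ for $j\notin\sigma$. So $\mathsf P$ is contained in $S_{1/2}^+$, it lies over $\sigma^\circ$, and on it $\xi_i=\rho_i+O(\|x\|h)$.

To find the class of $\mathsf P$, slide $\xi_i$ to $\rho_i$ and undo the deformation. Then use the left half strip to replace each factor $\mathsf H$ by $[\R]-[\R+2\pi\ii]$. All this takes place in $S_{1/2}'^+$, by \eqref{decay} for the first two moves and because $\xi_i\le1$ on the left half strip. Thus the class of $\mathsf P$ is $E$.

Now expand $\exp(-\sum_{j\notin\sigma}e^{u_j})$ as a power series. The bound on $\rho_j$ and \eqref{decay} allow termwise integration over $\mathsf P$. The term indexed by $l$ is
\[
x^l\prod_{j\notin\sigma}\frac{(-1)^{l_j}}{l_j!}\cdot\frac1{\Vol\sigma}\int_{\mathsf P}\ \prod_{i\in\sigma}\exp(-e^{u_i}-l_iu_i)\,du_i .
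\]
By \eqref{decay} we may replace $\mathsf P$ with $\mathsf H^\sigma$ in each term. Hankel's formula and $\sum l_i=-\deg\beta$ give \eqref{ZB}.
\end{proof}

In particular \eqref{ZB} extends holomorphically to all $\beta$ with $\Re\beta\in C^\circ$. This completes the proof of Theorem \ref{complex}. At a lattice point $\beta=c$, our $Z^A_c$ is Han's A-brane central charge. By \cite[Corollary 5.5]{Han}, the value of $Z^B_\beta$ there is his B-brane central charge.

\section{Matching the Galois actions}\label{secG}

\subsection{The \'etale sheaf of A-branes}\label{sheaves}

We work over $\Z[1/m]$. Let $Y_m\to Y$ be the covering by the torus with character lattice $\frac1mN$, and let $\cL_m$ be the direct image of $\Z/m$. For $f$ with coefficients in a separably closed field, put
\[
H_m(f)=H^d_{\text{\'et}}(T,\iota_!\cL_m(d)),\qquad \widehat H(f)=\varprojlim H_m(f).
\]
The transition maps are induced by traces. Over $\C$ and for small $\|x\|$, Theorem \ref{lattice} gives $H_m(f)\cong K_m$.

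Call $x\in\Gm^n$ \emph{nondegenerate} if, for each face $\Delta'$ of $\Delta$, the vector $\sum_{v_i\in\Delta'}x_iz^{v_i}v_i$ does not vanish at any geometric point $z$ of $Y$. The nondegenerate points form an open subscheme $\mathcal M\subset\Gm^n$.

We use the following standard result, see \cite[Th\'eor\`eme 4.7.1]{Katz} and \cite[Th.\ finitude, Appendice]{SGA}. Let $S$ be smooth over $\Z[1/m]$, let $X\to S$ be smooth, and let $D\subset X$ be a relative simple normal crossing divisor. Then a finite locally constant $\Z/m$-sheaf on $X\setminus D$ is tame along $D$. Its higher direct images on $X$ are locally constant on the strata and commute with base change on $S$. If $X\to S$ is proper, its direct images with compact support on $S$ are locally constant.

\begin{lemma}\label{sheaf}
There are constructible sheaves $\cG_m$ on the space $\mathbb A^n_{\Z[1/m]}$ of coefficients, compatible as $m$ varies, with the following properties.
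\begin{itemize}
\item[(i)] At a geometric point $x$ for which $\sum x_iz^{v_i}v_i$ has no zeros, the stalk of $\cG_m$ is the Pontryagin dual of $H_m(f)$.
\item[(ii)] $\cG_m$ is locally constant on $\mathcal M$.
\item[(iii)] $\cG_m$ is equivariant for the action $y\cdot x=(y^{-v_i}x_i)_i$ of $Y_m$.
\end{itemize}
The same holds with $\Z/m$ in place of $\cL_m$.
\end{lemma}

\begin{proof}
Remove from $T\times\mathbb A^n$ the zeros of $\sum x_iz^{v_i}v_i$, which lie on the universal hypersurface. In the remaining open set, the hypersurface is a smooth relative divisor. Let $\pi$ be the projection of this open set to $\mathbb A^n$, and put $\cG_m=R^d\pi_!R\iota_*\cL_m$. This sheaf commutes with base change. Since $\cL_m$ is self-dual, (i) is Poincar\'e-Verdier duality. The translations $z\mapsto yz$ of $Y_m$ give (iii).

For (ii), compactify $T$ using a smooth projective refinement of the normal fan of $\Delta$. Over $\mathcal M$, the toric boundary and the closure of $Z_f$ form a relative simple normal crossing divisor. The complex $R\iota_*\cL_m$ is built by exact triangles from $\iota_!\cL_m$ and locally constant sheaves on $Z_f$. Apply the quoted result to $V$ and to $Z_f$.
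\end{proof}

We write $\mathcal H_m$ for the dual of $\cG_m|_{\mathcal M}$. Its stalks are the groups $H_m(f)$.

\subsection{A henselian neighborhood of the large radius limit}

Let $\mathbb L\subset\Z^n$ be the lattice of relations among the $v_i$. Let $\mathcal C\subset\mathbb L_\R$ be the cone spanned by the exponents of the monomials $q_{\sigma j}$. It spans $\mathbb L_\R$. Since $\Sigma$ is regular, some $w\in\Z^n$ is positive on $\mathcal C\setminus0$.

Let $A=\oo[\mathcal C\cap\mathbb L]$. Let $A^h$ be its henselization at the maximal ideal generated by $p$ and the nonconstant monomials. Define
\[
U=\Spec\big(A^h\otimes_A\oo[\Z^n]\big),\qquad \widetilde U=\Spec\big(A^h\otimes_A\oo'[\Z_{(p)}^n]\big).
\]
Thus $\widetilde U$ is obtained from $U$ by adjoining $\oo'$ and all the roots $x_i^{1/m}$. It is a profinite \'etale Galois covering with group $\Pi=(\widehat\Z')^n\rtimes G$. The element $(\kappa,g)$ acts on functions by $g$ on $\oo'$ and by $x_i^{1/m}\mapsto\zeta_m^{\kappa_i}x_i^{1/m}$. It acts on points from the right.

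The ring $\widetilde A=\oo'[\mathcal C\cap(\mathbb L\otimes\Z_{(p)})]$ is a normal domain. It is integral over $A$ and has a single prime over our maximal ideal. Hence $\widetilde A^h=A^h\otimes_A\widetilde A$ is its henselization, and is a strictly henselian domain.

\begin{lemma}\label{connected}
The scheme $\widetilde U$ is connected, and the map $x:U\to\Gm^n$ has image in $\mathcal M$.
\end{lemma}

\begin{proof}
The lattice $\mathbb L$ is a direct summand of $\Z^n$. So the coordinate ring of $\widetilde U$ is the group ring of a torsion-free abelian group over a localization of $\widetilde A^h$. It is therefore a domain.

Take a geometric point of $U$. Choose a valuation ring of its field that dominates the image of $A^h$. For this valuation $\|x\|<1$ and $\nu$ is a unit. By Lemma \ref{dominant}, the largest terms of $\sum_{v_i\in\Delta'}x_iz^{v_i}v_i$ are indexed by a simplex of $\Sigma$. Its vertices remain linearly independent over the residue field, so the sum is nonzero.
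\end{proof}

\subsection{The mirror of restriction to a fixed point}

Let $b_\sigma\in\mathbb A^n$ be the coefficient vector of $f_\sigma$. Apply Theorem \ref{lattice} to the configuration $\{v_i\}_{i\in\sigma}$, with $t=0$. It identifies $H_m(f_\sigma)$, taken over $\bar\Q\subset\C$, with $K_{\sigma,m}$. Here $R^\kappa$ acts as translation by the torsion point $y_\kappa\in Y_m(\oo')$ given by
\[
y_\kappa^c=\exp\Big(2\pi\ii\sum_{i\in\sigma}\kappa_ic_i\Big)\qquad\text{for }c=\sum_{i\in\sigma}c_iv_i\in\tfrac1mN .
\]
Lemma \ref{sheaf} for the same configuration shows that $b_\sigma^*\cG_m$ is locally constant over $\Z[1/m\nu]$. So $G$ acts on $H_m(f_\sigma)$. By Proposition \ref{simplex} this action is
\begin{equation}\label{local}
g(E)=(\widehat\Gamma_g)_\sigma\,\psi^{\chi(g)}(E),\qquad E\in K_{\sigma,m}.
\end{equation}

Define $y_\sigma\in Y_m(\widetilde U)$ by $y_\sigma^c=\prod_{i\in\sigma}x_i^{c_i}$. The point $q_\sigma=y_\sigma\cdot x$ has coordinates $1$ for $i\in\sigma$ and $q_{\sigma j}$ for $j\notin\sigma$. So it extends to a map $\Spec\widetilde A^h\to\mathbb A^n$, which equals $b_\sigma$ on the closed subscheme $\Spec\oo'$. On a strictly local scheme, the sections of a sheaf form its stalk at the closed point. Using Lemma \ref{sheaf}(iii), we obtain
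\begin{align*}
K_{\sigma,m}^\vee=\Gamma(\Spec\oo',b_\sigma^*\cG_m)&=\Gamma(\Spec\widetilde A^h,q_\sigma^*\cG_m)\\
&\longrightarrow\Gamma(\widetilde U,q_\sigma^*\cG_m)\cong\Gamma(\widetilde U,x^*\cG_m).
\end{align*}
Its dual is a morphism from $\mathcal H_m|_{\widetilde U}$ to the constant sheaf $K_{\sigma,m}$. We denote the stalk of this morphism at a geometric point $\tilde x$ by
\[
\res_{\sigma,\tilde x}:H_m(f)\to K_{\sigma,m}.
\]
These maps are compatible as $m$ varies. They satisfy
\begin{equation}\label{transform}
\res_{\sigma,\tilde x\cdot(\kappa,g)}=g^{-1}\circ R^\kappa\circ\res_{\sigma,\tilde x}.
\end{equation}
Indeed, $(\kappa,1)$ multiplies $y_\sigma$ by $y_\kappa$. The point $y_\kappa$ fixes $b_\sigma$ and acts on $H_m(f_\sigma)$ by $R^\kappa$. Its action on $\cG_m$ is a map of sheaves, so it commutes with specialization. The element $(0,g)$ fixes $y_\sigma$ and $q_\sigma$. Since $\cG_m$ is defined over $\Z[1/m]$, this element acts only on $\Gamma(\Spec\oo',b_\sigma^*\cG_m)$.

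We now compare these maps with $\mir$. Let $\mathcal O$ be the ring of convergent Puiseux series in $s$ with nonnegative exponents. It is henselian, and its fraction field is algebraically closed. The substitution $x_i^{1/m}\mapsto s^{w_i/m}$ maps $\widetilde A$ to $\mathcal O$. Because $\widetilde A^h$ is ind-\'etale over $\widetilde A$, this extends to a map $\widetilde A^h\to\mathcal O$ lifting $\widetilde A^h\to\oo'\subset\C$. We obtain a geometric point $\tilde x_0$ of $\widetilde U$.

By the comparison theorem for constructible sheaves, the stalk of $\mathcal H_m$ at $\tilde x_0$ is the group of germs of flat sections along the ray $x_i=s^{w_i}$, $s\to0^+$. Theorem \ref{lattice}, with real logarithms, identifies this stalk with $K_m$.

\begin{proposition}\label{compare}
We have $\res_{\sigma,\tilde x_0}(\mir E)=E_\sigma$ for all $E\in K_m$.
\end{proposition}

\begin{proof}
Under the comparison theorem, specialization of stalks becomes restriction of germs in the classical topology. The finitely many germs of $\cG_m$ at $b_\sigma$ extend to a polydisc. Pulling them back along $q_\sigma$ gives maps $\res_{\sigma,t}:H_m(f)\to K_{\sigma,m}$. These are defined and locally constant on a convex set $\{t:\|x\|<\varepsilon_m\}$, and along our ray they agree with $\res_{\sigma,\tilde x_0}$. As in \eqref{transform}, we have $\res_{\sigma,t+2\pi\ii a}=R^a\res_{\sigma,t}$.

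Along the segment $q_\sigma(s)$, $0\le s<\varepsilon$, all coefficients are nonnegative. So the positive real locus is a closed submanifold that avoids every hypersurface of this family, including the one at $s=0$. Its positive lift to $Y_m$ varies continuously. It therefore defines a class in $H^d(T(\C)\times[0,\varepsilon),\iota_!\cL_m)$, whose pairing with a section of $\cG_m$ is independent of $s$.

Hence $\res_{\sigma,t}\mir_t(1)=1$ on the ray. By Theorem \ref{lattice}(i) this holds for all $t$ in the convex set. Then Theorem \ref{lattice}(iii) gives
\[
\res_{\sigma,t}\mir_t(R^a)=R^a\res_{\sigma,t-2\pi\ii a}\mir_{t-2\pi\ii a}(1)=(R^a)_\sigma .
\]
The classes $R^a$ span $K_m$.
\end{proof}

\subsection{Proof of the main theorem}

\begin{theorem}\label{sheafthm}
The map $\mir$ extends to an isomorphism from the constant sheaf $K_m$ on $\widetilde U$ to $\mathcal H_m|_{\widetilde U}$. Its stalks satisfy
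\begin{equation}\label{descent}
\mir_{\tilde x\cdot(\kappa,g)}(E)=\mir_{\tilde x}\big(\widehat\Gamma_g\,R^{-\kappa}\,\psi^{\chi(g)}(E)\big).
\end{equation}
The same holds for $K_0(\PS)\otimes\Z/m$ and the sheaf with stalks $H^d_{\text{\'et}}(T,Z_f;\Z/m(d))$.
\end{theorem}

\begin{proof}
By Lemmas \ref{sheaf} and \ref{connected}, the $\mathcal H_m$ are locally constant sheaves on the connected scheme $\widetilde U$. So $\pi_1(\widetilde U,\tilde x_0)$ acts on the limit $\widehat K$ of their stalks. The maps $\res_\sigma$ go to constant sheaves, so they are invariant under this action. By Proposition \ref{compare} and Lemma \ref{nzd}(ii), they are jointly injective on $\widehat K$. Thus the action on $\widehat K$ is trivial, and so is the action on each quotient $K_m$. This gives the isomorphism of sheaves.

By connectedness, $\res_{\sigma,\tilde x}\mir_{\tilde x}(E)=E_\sigma$ at every $\tilde x$. Let $E\in\widehat K$, and apply $\res_{\sigma,\tilde x\cdot(\kappa,g)}$ to the two sides of \eqref{descent}. By \eqref{local} and \eqref{transform}, both give $E_\sigma$. Joint injectivity proves \eqref{descent}.

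Finally, the trace $\cL_m\to\Z/m$ induces a map of locally constant sheaves from the $M$-coinvariants of $\mathcal H_m$ to the non-equivariant sheaf. It is an isomorphism at $\tilde x_0$ by Theorem \ref{lattice}, and hence everywhere.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
(a) Since $\|x\|<1$, the point $x$ maps $A$ to the valuation ring of $F$, and our maximal ideal into the maximal ideal. The valuation ring is henselian, so this map extends to $A^h$. Thus $x$ is an $F$-point of $U$. The choices of $\oo'\to\bar F$ and of the roots $x_i^{1/m}$ lift it to $\tilde x\in\widetilde U(\bar F)$.

For $g\in\Gal(\bar F/F)$ we have $g(\tilde x)=\tilde x\cdot(\kappa(g),g)$. Also $g(\mir_{\tilde x}E)=\mir_{g(\tilde x)}E$, because $\mir$ is a map of sheaves. Now \eqref{descent} gives \eqref{formula}.

(b) Take $p=0$, so that $\Pi$ is the \'etale fundamental group of $\Gm^n$ over $\Q$. The action on $K_m$ appearing in \eqref{descent} defines a locally constant sheaf $\mathcal K_m$ on this torus. Theorem \ref{sheafthm} says that $\mathcal K_m|_U\cong\mathcal H_m|_U$.

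Let $S=\Spec A$. Then $\Spec A^h$ is the limit of the affine \'etale neighborhoods $S'\to S$ with a rational point over the origin. For one such $S'$, the scheme $S'\times_S\Gm^n$ already maps to $\mathcal M$ and the isomorphism is defined on it. By Hensel's lemma, or the implicit function theorem, the image of $S'(F)$ contains a neighborhood of the origin in $S(F)$. So every $x$ with $\|x\|$ small lifts to an $F$-point of $S'\times_S\Gm^n$. Taking stalks at this point gives the assertion. The same argument applies in the non-equivariant case.
\end{proof}

\section{Consequences and examples}\label{secC}

\begin{corollary}\label{hypersurface}
In case (a), let $\ell$ be a prime different from the residue characteristic. Then the Galois module
\[
\operatorname{coker}\big(H^{d-1}_{\text{\'et}}(T_{\bar F},\Z_\ell(d))\to H^{d-1}_{\text{\'et}}(Z_{f,\bar F},\Z_\ell(d))\big)
\]
is the group of classes of rank zero in $K_0(\PS)\otimes\Z_\ell$, with the action \eqref{formula}.
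\end{corollary}

\begin{proof}
The cokernel is the kernel of $H^d(T,Z_f)\to H^d(T)$. This is a map of locally constant sheaves on $\widetilde U$, so it can be computed at $\tilde x_0$. There every $\mir(R^a)$ maps to the class of $\R_{>0}^d$, which generates $H^d(T)$.
\end{proof}

For the next two results take $F=\Q((s))$ and $x_i=s^{w_i}$. Let $\Gal(\bar\Q/\Q)$ act on the coefficients of Puiseux series, so that all $\kappa_i$ vanish.

\begin{corollary}
Let $\mathrm{Mon}$ be the closure in $\operatorname{Aut}(K_0(\PS)\otimes\widehat\Z)$ of the monodromy group of $\mathcal M(\C)$. The operators $\widehat\Gamma_g\psi^{\chi(g)}$ normalize $\mathrm{Mon}$. Together with $\mathrm{Mon}$, they generate the image of the \'etale fundamental group of $\mathcal M_\Q$.
\end{corollary}

\begin{proof}
The Puiseux point splits the homotopy exact sequence $1\to\pi_1(\mathcal M_{\bar\Q})\to\pi_1(\mathcal M_\Q)\to\Gal(\bar\Q/\Q)\to1$. The splitting acts by \eqref{formula}.
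\end{proof}

Suppose that $g$ fixes the roots of unity of $\ell$-power order. By a theorem of Anderson, Coleman and Ihara-Kaneko-Yukinari \cite{And89,Coleman,IKY}, the pro-$\ell$ part of $B_g$ satisfies
\[
\log B_g(e^{\lambda_1},e^{\lambda_2})=\sum_{k\ge3\text{ odd}}\frac{c_k(g)}{k!}\big(\lambda_1^k+\lambda_2^k-(\lambda_1+\lambda_2)^k\big),
\]
where $c_k$ is a nonzero rational multiple of the $k$-th Soul\'e character.

\begin{corollary}\label{soule}
If $\PS$ is a manifold, then such an element $g$ acts on $K_0(\PS)\otimes\Q_\ell=H^*(\PS,\Q_\ell)$ as multiplication by
\[
\exp\Big(\sum_{k\ge3\text{ odd}}c_k(g)\,ch_k(T\PS)\Big).
\]
\end{corollary}

\begin{proof}
The $R_i$ are unipotent, so only the pro-$\ell$ part of $B_g$ contributes. The sum for $\log\widehat\Gamma_g$ telescopes. Now use $\sum D_i=0$ and $ch_k(T\PS)=\sum D_i^k/k!$.
\end{proof}

For $F=\R$ the theorem concerns the hypersurfaces of Viro's patchworking. Relations between real loci and the cohomology of the mirror were found earlier in \cite{AP,MR}. The following formula allows any regular triangulation and any signs.

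\begin{corollary}
Let $x\in(\R^*)^n$ with $\|x\|$ small, and put $\mathcal E=\mathcal O(\sum_{x_i<0}D_i)$. Let $\varrho$ be the rank of the operator $E\mapsto E+\mathcal E\otimes E^\vee$ on $K_0(\PS)\otimes\mathbb F_2$. Then
\[
\sum_k\dim H^k\big((\R^*)^d,Z_f(\R);\mathbb F_2\big)=\Vol\Delta-2\varrho .
\]
\end{corollary}

\begin{proof}
Let $g$ be complex conjugation, and take $\Im t_i\in\{0,\pi\}$. Then $B_g=1$ and $\chi(g)=-1$. Also $\kappa_i(g)$ is $-1$ for $x_i<0$ and $0$ otherwise. So $g$ acts by $E\mapsto\mathcal E\otimes E^\vee$.

By the localization theorem for involutions \cite[Chapter VII]{Bredon}, the left side is the dimension of the equivariant $\mathbb F_2$-cohomology of $(T(\C),Z_f(\C))$ in any large degree. By Theorem \ref{lattice}, the ordinary cohomology of this pair lies in degree $d$ only. So this dimension is that of $\ker(1+g)/\operatorname{im}(1+g)$, which is $\Vol\Delta-2\varrho$.
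\end{proof}

\begin{example}
For local $\PP^2$, take $f=1+z_1+z_2+q/(z_1z_2)$. Then $K_0=\Z[h]/h^3$ with $h=1-\mathcal O(-1)$, and $\widehat\Gamma_g\equiv1\bmod h^2$ by \eqref{normal}. Writing $\chi=\chi(g)$, formula \eqref{formula} gives
\[
g(h)=\chi h-\chi\Big(\kappa_q(g)+\frac{\chi-1}2\Big)h^2,\qquad g(h^2)=\chi^2h^2 .
\]
So the module in Corollary \ref{hypersurface} is a Tate twist of the Kummer extension of $-q$. This agrees with Tate uniformization. The mirror curve has $j$-invariant $-(1+24q)^3/(q^3(1+27q))$, so it is $3$-isogenous to a Tate curve with parameter $-q+O(q^2)$.
\end{example}

The last two examples show that the hypotheses of case (a) are needed.

\begin{example}\label{sharp1}
Let $F=\Q_p$ and $f=1+z/p+z^2$. Here $\Sigma$ has two segments, $\nu=1$ and $\|x\|<1$. The roots of $f$ are $\alpha^{\pm1}$, where $\alpha=-p(1+\alpha^2)$. So $H^1_{\text{\'et}}(T,Z_f;\Z_p(1))$ is the Kummer extension of $\alpha^2$, whereas \eqref{formula} gives that of $p^2$.

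If these two modules were isomorphic, the classes of $\alpha^2$ and $p^2$ in the $p$-adic completion of $\Q_p^*$ would be proportional. They have the same nonzero valuation, so they would be equal. But their ratio $(1+\alpha^2)^2$ is a principal unit of infinite order. Hence (a) fails when $m$ is a large power of $p$.
\end{example}

\begin{example}\label{sharp2}
Let $F=\Q_2$ and $f=1+2z+z^2$. Here $\Sigma$ has one segment, $\nu=2$ and $\|x\|<1$. The hypersurface is a single point, so $H^1(T,Z_f)$ has rank one, whereas $K_0(\PS)$ has rank two.
\end{example}

\appendix

\section{An identity of adelic Beta functions}\label{app}

We compute the Galois action for $f_\sigma$. The argument uses the inductive structure of Fermat varieties due to Shioda and Katsura \cite{SK}.

\begin{proposition}\label{simplex}
On $\widehat H(f_\sigma)=\widehat K_\sigma$, an element $g\in\Gal(\bar\Q/\Q)$ acts by $E\mapsto(\widehat\Gamma_g)_\sigma\,\psi^{\chi(g)}(E)$.
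\end{proposition}

\begin{proof}
Relabel $\sigma$ as $\{1,\dots,r\}$, keeping the order. By \eqref{normal},
\[
(\widehat\Gamma_g)_\sigma=\prod_{k=2}^rB_g(R_1\cdots R_{k-1},R_k).
\]
Let $e_\sigma$ be the class of the positive real locus, which corresponds to $1\in\widehat K_\sigma$. Since $g(y_\kappa)=y_{\chi(g)\kappa}$, we have $g(Ee_\sigma)=\psi^{\chi(g)}(E)\,g(e_\sigma)$. So it is enough to find the element $\theta\in\widehat K_\sigma$ with $g(e_\sigma)=\theta e_\sigma$.

Let $V_m\subset Y_m$ be the preimage of $V$. The functions $s_k=z^{v_k/m}$ define a finite map from $V_m$ to the hypersurface $s_1^m+\dots+s_r^m=1$ in $\Gm^r$. Let $Q_m$ be the open subset of this hypersurface where no partial sum $s_1^m+\dots+s_k^m$ vanishes. Restriction and finite pushforward give Galois equivariant maps
\[
H_m(f_\sigma)\to H^d_{\text{\'et}}(V,\cL_m(d))=H^\BM_d(V_m;\Z/m)\to H_d^\BM(Q_m;\Z/m).
\]
The composite sends $e_\sigma$ to the positive real locus $e_Q$ of $Q_m$. It is $\widehat K_\sigma$-linear, where $R_k$ multiplies $s_k$ by $\zeta_m$.

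Let $(s_k',s_k'')$, $2\le k\le r$, be coordinates on $(\Phi_m\setminus\partial\Phi_m)^d$, and put $s_1''=1$. The formulas
\[
s_k=s_k''\prod_{j>k}s_j'
\]
give $s_1^m+\dots+s_k^m=\prod_{j>k}(s_j')^m$. So they define a finite map $(\Phi_m\setminus\partial\Phi_m)^d\to Q_m$ over $\Q$. It sends $e\times\dots\times e$ to $\pm e_Q$. It turns the automorphisms $X_1,X_2$ of the $k$-th factor into $R_1\cdots R_{k-1}$ and $R_k$. Exterior products are Galois equivariant, so $g(e_Q)=(\widehat\Gamma_g)_\sigma e_Q$. Thus $\theta-(\widehat\Gamma_g)_\sigma$ annihilates $e_Q$ for every $m$.

It remains to see that such an annihilator is zero. The Pochhammer loop in $\C\setminus\{0,1\}$ lifts to a closed loop in $\Phi_m\setminus\partial\Phi_m$. A suitable lift crosses the arcs $e$, $X_1e$, $X_1X_2e$ and $X_2e$ with alternating signs, and meets no other translate of $e$. Let $\gamma$ be the image in $Q_m$ of the product of $d$ such loops. The map
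\[
a\longmapsto\sum_{\kappa\in(\Z/m)^r}\big((R^{\kappa}a)\cdot\gamma\big)\,R^{-\kappa}
\]
is $\widehat K_\sigma$-linear on $H_d^\BM(Q_m;\Z/m)$. It sends $e_Q$ to
\[
\pm\prod_{k=2}^r\big(1-(R_1\cdots R_{k-1})^{-1}\big)\big(1-R_k^{-1}\big).
\]
By Lemma \ref{nzd}(i), this product is not a zero divisor in $\widehat K_\sigma$. Hence $\theta=(\widehat\Gamma_g)_\sigma$.
\end{proof}

\end{document}
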